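\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[CLOSED CURRENTS IN THE MINIMAL KERNEL]{CLOSED CURRENTS IN THE MINIMAL KERNEL OF A WEAKLY COMPLETE SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a complex space with a smooth plurisubharmonic exhaustion function; it may be singular and need not be K\"ahler. We split $X$ into the classes of points which smooth plurisubharmonic functions do not separate, and prove that each class is either a single point outside the minimal kernel or carries a nonzero closed positive current of bidimension $(1,1)$.

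This gives a solution of the Levi problem for these spaces: $X$ is Stein if and only if it carries no such current with compact support. In particular, a weakly complete manifold tamed by an exact symplectic form is Stein.

The proof turns an exact form which tames the complex structure near one class into a strictly plurisubharmonic function, by means of a complex Monge--Amp\`ere equation and a minimax argument.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

We call a complex space $X$ \emph{weakly complete} if it has a smooth plurisubharmonic exhaustion function. When this function can be chosen strictly plurisubharmonic, $X$ is Stein, by the theorems of Grauert \cite{Gr} and Narasimhan \cite{Na}. The Levi problem for weakly complete spaces asks what can prevent such a choice.

A compact complex curve certainly does. Grauert's pseudoconvex domains in complex tori (see \cite{NaICM}) show that curves are not the only obstruction: they may contain no compact curve at all, and are filled instead by Levi-flat hypersurfaces whose foliation has an invariant transverse measure.

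These two obstructions are of the same nature. Each defines a nonzero closed positive current of bidimension $(1,1)$ with compact support, which we call, for short, a \emph{positive cycle}. By Stokes' theorem, no smooth function is strictly plurisubharmonic near the support of a positive cycle. Does a weakly complete space which is not Stein always contain one?

The answer is affirmative in several special situations. For domains in infinitesimally homogeneous manifolds, Hirschowitz \cite{Hi} finds a relatively compact entire curve, and hence an Ahlfors current. For surfaces with a real analytic exhaustion function, the answer can be read off the classification of Mongodi, Slodkowski and Tomassini \cite{MST}. Other work on the Levi problem in this setting assumes the existence of holomorphic functions \cite{Oh,CX}, a curvature condition \cite{Tk}, or a bundle structure over a compact K\"ahler manifold \cite{Ta}.

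The closest general result is due to Sibony \cite[Theorem 4.3]{Si}: a weakly complete manifold is Stein if and only if it carries no \emph{Levi current} with compact support, that is, no nonzero compactly supported positive current $T$ of bidimension $(1,1)$ with $dd^cT=0$. Bianchi and Mongodi \cite{BM} related these currents to the \emph{minimal kernel} $\Sigma$ of Slodkowski and Tomassini \cite{ST}, the set of points near which no smooth plurisubharmonic exhaustion function is strictly plurisubharmonic. However, the equation $dd^cT=0$ is much weaker than $dT=0$. Every compact Riemann surface lamination in a complex manifold carries a Levi current, while many carry no positive cycle.

We prove that the answer is always affirmative, and that positive cycles are found in every piece of the minimal kernel. Two points of $X$ are \emph{indistinguishable} if every smooth plurisubharmonic function on $X$ takes the same value at both (we borrow the term from \cite{KO}; see also \cite{Si,Sl}). The equivalence classes of this relation, which are compact, will simply be called \emph{classes}.

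\begin{mainthm}
Let $X$ be a weakly complete complex space. For each class $F$ of $X$, exactly one of the following holds:
\begin{itemize}
\item[i)] $F$ is a single point, which does not belong to $\Sigma$;
\item[ii)] $F$ is contained in $\Sigma$ and supports a positive cycle.
\end{itemize}
Furthermore,
\begin{itemize}
\item[a)] $X$ is Stein if and only if it carries no positive cycle;
\item[b)] $X$ is a modification of a Stein space at finitely many points if and only if one compact set contains the supports of all positive cycles.
\end{itemize}
Statement \emph{a)} holds also for spaces having only a continuous plurisubharmonic exhaustion function.
\end{mainthm}

The last class of spaces is strictly larger, by \cite{CX}. There is no assumption on the singularities of $X$, on the existence of a K\"ahler metric, or on the analyticity of the exhaustion function.

A level set of a smooth plurisubharmonic function is a union of classes. Thus \emph{every nonempty level of the minimal kernel supports a positive cycle}. On manifolds, the levels of $\Sigma$ for an exhaustion function were known to have the local maximum property \cite{ST,MST}, and hence to support Levi currents \cite{BM}.

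Recall that a real $2$-form $\Omega$ \emph{tames} a complex structure $J$ if $\Omega(\xi,J\xi)>0$ for all $\xi\ne0$. An exact taming form excludes positive cycles, so a) has the following consequence.

\begin{corollary}\label{tame}
A complex manifold is Stein if and only if it has a continuous plurisubharmonic exhaustion function and is tamed by an exact symplectic form.
\end{corollary}

For instance, a weakly complete complex structure on $\R^{2n}$ which is tamed by some symplectic form is Stein. Since taming is an open condition on $J$ in the fine $C^0$ topology, so is being Stein, among weakly complete structures. For compact manifolds, the passage from taming forms to K\"ahler forms is the Streets--Tian conjecture, a proof of which has been announced in \cite{V}; we make no use of it.

\medskip

Let us describe the proof. If a class $F$ supports no positive cycle, the duality of Sullivan \cite{Su} and Harvey--Lawson \cite{HL} gives an exact form which is taming near $F$. We cut it off by a strictly convex function of finitely many plurisubharmonic functions; such combinations were used in \cite[\S3]{MST} to isolate joint level sets. The outcome is an exact form whose $(1,1)$-part $\theta$ is semipositive on a whole sublevel set, and positive near $F$. Then:
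\begin{itemize}
\item[1)] exactness yields a Poincar\'e inequality along the current $(dd^cv)^{n-1}$, for every bounded plurisubharmonic $v$ vanishing at the boundary;
\item[2)] this inequality, applied to solutions of Monge--Amp\`ere equations, produces a plurisubharmonic function $v<0$ with $dd^cv\ge\lambda|v|\theta$, where $\lambda>0$;
\item[3)] the function $-\log(-v)$ has zero Lelong numbers, so it can be smoothed with an arbitrarily small loss of positivity.
\end{itemize}
The integration by parts in 1) is modelled on those of Gromov \cite{Gro} and B\l ocki \cite{Bl}. In 2) we use an idea of Chiose \cite{Ch} and Popovici \cite{Po}, who combine Lamari's duality \cite{La} with a Monge--Amp\`ere equation whose right hand side is built from a test form. Step 3) rests on Demailly's regularization theorem \cite{D92,BK}.

Section \ref{ex} contains examples. The form $\theta$ is constructed in Section \ref{levels}, and steps 1)--3) are carried out in Section \ref{one}. In Section \ref{two} we treat singularities and prove the Main Theorem. Three lemmas of a standard nature are placed in the Appendix.

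\section{Examples}\label{ex}

Throughout, $d^c=i(\bar\partial-\partial)$ and $\HH$ is the upper half-plane.

\begin{example}
Let $X$ be the complement of the zero section in a unitary flat line bundle of infinite order over an elliptic curve. The function $\chi=\log|\cdot|$ is pluriharmonic and $\chi^2$ is an exhaustion function. The level sets of $\chi$ are foliated by dense entire curves, so they are the classes of $X$. There is no compact curve in $X$, and $\{\chi=c\}$ supports the positive cycle $dd^c\max(\chi,c)$.
\end{example}

\begin{example}
Weak completeness is essential. Let $\Gamma\subset \mathrm{PSL}_2(\R)$ be a torsion free cocompact lattice, and consider the Levi-flat hypersurface $M=(\HH\times\R\PP^1)/\Gamma$ in $(\HH\times\PP^1)/\Gamma$. Let $P(z,t)=\operatorname{Im}z/|z-t|^2$ be the Poisson kernel. The current $\int P(z,t)[\HH\times\{t\}]\,dt$ descends to a Levi current on $M$, so no smooth function is strictly plurisubharmonic near $M$.

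On the other hand, the leafwise form $-d^c_z\log P$ is $\Gamma$-invariant and its differential is positive on the leaves. If $\beta$ is a smooth extension of it and $r$ is a defining function of $M$, then $d\beta+A\,dd^c(r^2)$ is taming near $M$ for large $A$. So a small neighbourhood of $M$ carries no positive cycle, and is not Stein.
\end{example}

\begin{example}\label{inoue}
The following variant of Inoue's construction \cite{In} shows what may happen without a K\"ahler metric. The irreducible polynomial $x^4-7x^3+10x^2+1$ has two real roots $1<\mu_1<\mu_2$ and two nonreal roots $\nu,\bar\nu$. The three corresponding embeddings identify $\Z[\mu_1]$ with a lattice $\Lambda\subset\R^2\times\C$. Let $X$ be the quotient of $\C\times\HH\times\C$ by the translations in $\Lambda$ and by
$$(z_1,z_2,z_3)\longmapsto(\mu_1z_1,\mu_2z_2,\nu z_3).$$
Write $z_j=x_j+iy_j$ and $a=\log\mu_1/\log\mu_2<1$. Then $s=y_1y_2^{-a}$ is a proper function $X\to\R$. If the integer $p$ satisfies $2p(1-a)>1$, then $s^{2p}$ is convex in $y=(y_1,y_2)$, strictly so where $y_1\neq0$. Hence $X$ is weakly complete.

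The $z_3$-lines are dense in the real $4$-tori $\{y=\mathrm{const}\}$, so a smooth plurisubharmonic function is a convex function of $y$. It follows that the classes are the hypersurface $\{s=0\}$ and the tori outside it. On each torus, the $z_3$-lines and the measure $dx_1dx_2$ define a positive cycle. These cycles are all homologous, and the monodromy rescales them by $\mu_1\mu_2\ne1$; thus they are homologous to zero, and $X$ is not K\"ahler. The class $\{s=0\}$ also supports a Levi current which is not closed, obtained by integrating the $z_2$-leaves, with weight $y_2$, against Lebesgue measure in $(x_1,z_3)$. So the positive cycle given by the Main Theorem may point in other directions than a given Levi current.
\end{example}

\section{Levels and taming forms}\label{levels}

\subsection{Some preliminary remarks}
Complex spaces are reduced, Hausdorff and second countable. A smooth form, a plurisubharmonic function, a smooth (strictly) plurisubharmonic function, or a Hermitian form on a complex space $X$ is locally the restriction of an object of the same kind under an embedding in some $\C^N$. Smooth forms are identified when they agree on $X_\reg$, and currents are defined by duality; see \cite[\S1]{D85}. We fix a Hermitian form $\omega$ on $X$.

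Inequalities between $(1,1)$-forms are understood on $X_\reg$. They pass to every closed subspace $Y$: indeed they pass by continuity to a resolution of $X$, and tangent vectors at generic points of $Y$ lift to the resolution.

A current $T$ of bidimension $(1,1)$ is \emph{positive} if $\la T,\eta\ra\ge0$ for all test forms $\eta\ge0$. By the previous remark, a positive cycle on $Y$ is one on $X$. A positive cycle $T$ satisfies $\la T,\omega\ra>0$. Hence there is no $1$-form $\beta$ with $(d\beta)^{1,1}\ge\omega$ near its support, and, in particular, no smooth strictly plurisubharmonic function there. The converse is the duality of \cite{Su,HL}, whose proof works on singular spaces.

\begin{lemma}\label{HB}
If a compact set $F\subset X$ supports no positive cycle, there is a smooth real $1$-form $\beta$ on $X$ such that $(d\beta)^{1,1}\ge2\omega$ near $F$.
\end{lemma}
\begin{proof}
We may assume that $F$ contains a point which is not isolated in $X$. For a smooth real $2$-form $\eta$, let $p(\eta)$ be the infimum of the numbers $t$ such that $\eta^{1,1}\le t\omega$ near $F$. Then $p$ is finite and sublinear. If $p(d\beta)<0$ for some $\beta$, a negative multiple of $\beta$ has the required property.

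Otherwise, the Hahn--Banach theorem gives a linear functional $T\le p$ which vanishes on exact forms. The inequality $T\le p$ shows that $T$ is a current of order zero and bidimension $(1,1)$, positive and supported in $F$. As $\la T,-\omega\ra\le p(-\omega)=-1$, it is not zero. So $T$ is a positive cycle, against the hypothesis.
\end{proof}

\subsection{Admissible forms}
The form given by Lemma \ref{HB} is useful only near $F$, which need not have pseudoconvex neighbourhoods. We shall replace it with a form of the following kind.

\begin{definition}
A smooth real $1$-form $\alpha$ on a complex manifold is \emph{admissible} on an open set $U$ if $\|\xi\|^2:=d\alpha(\xi,J\xi)\ge0$ and, for some constant $C$,
\begin{equation}\label{adm}
|\alpha(\xi)|\le C\|\xi\|,\qquad |d\alpha(\xi,\zeta)|\le C\|\xi\|\,\|\zeta\|
\end{equation}
for all real tangent vectors $\xi,\zeta$ at points of $U$.
\end{definition}

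Consider now the following data on a complex space $X$:
\begin{itemize}
\item[$(*)$] a continuous plurisubharmonic function $\varphi$ such that $\{\varphi\le c_0\}$ is compact for some $c_0>0$; a map $w=(w_1,\dots,w_m)$, $m\ge0$, with smooth plurisubharmonic components; and the compact set $F=\{\varphi\le0,\ w=0\}$.
\end{itemize}

\begin{proposition}\label{cut}
In the situation $(*)$, assume that $F$ supports no positive cycle. Then there are $c\in(0,c_0)$ and a smooth real $1$-form $\alpha$ on $X$ such that $\alpha$ is admissible on $X_\reg\cap\{\varphi<c\}$ and $(d\alpha)^{1,1}\ge\omega$ near $F$.
\end{proposition}
\begin{proof}
Take $\beta$ as in Lemma \ref{HB}. By compactness, $(d\beta)^{1,1}\ge2\omega$ on $\{\varphi\le c,\ |w|\le c\}$ for some $c\in(0,c_0)$. Choose a smooth function on $\R^m$ with values in $[0,1]$, equal to $1$ near the origin and supported in the ball of radius $c$, and let $\chi$ be its composition with $w$ (if $m=0$, $\chi=1$). Put
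$$\alpha=\chi^2\beta+A\,d^c\sum_je^{w_j},$$
so that
\begin{equation}\label{dalpha}
d\alpha=\chi^2d\beta+2\chi\,d\chi\wedge\beta+A\sum_je^{w_j}(dd^cw_j+dw_j\wedge d^cw_j).
\end{equation}
Write $|\xi|^2=\omega(\xi,J\xi)$ and
$$q(\xi)^2=\sum_j(dd^cw_j+dw_j\wedge d^cw_j)(\xi,J\xi).$$
On $\{\varphi<c\}$, which is relatively compact, the $w_j$ are bounded, and $\beta$, $d\beta$ are bounded with respect to $\omega$. Moreover $|d\chi(\xi)|\le C'q(\xi)$. Therefore
$$|2\chi\,(d\chi\wedge\beta)(\xi,J\xi)|\le\chi^2|\xi|^2+C''q(\xi)^2,$$
and for large $A$ we obtain
$$d\alpha(\xi,J\xi)\ge\chi^2|\xi|^2+q(\xi)^2 .$$
Each term of $\alpha$ and of \eqref{dalpha} is bounded with respect to the seminorm $\chi|\xi|+q(\xi)$; for the last sum in \eqref{dalpha} this is the Cauchy--Schwarz inequality. This proves \eqref{adm}. Finally, $\chi=1$ near $F$.
\end{proof}

\section{Existence of strictly plurisubharmonic functions - I}\label{one}

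In this section $M$ is a complex manifold of dimension $n\ge1$, $\varphi$ is a continuous plurisubharmonic function on $M$, and $U\Subset M$ is a connected component of $\{\varphi<0\}$. We are given a $1$-form $\alpha$ on $M$ which is admissible on $U$, and we write
$$\Omega=d\alpha,\qquad\theta=\Omega^{1,1}\ge0 .$$
Our aim is the following result.

\begin{theorem}\label{key}
Assume that $\theta$ is positive definite at some point of $U$. Then there are a constant $\lambda>0$ and a plurisubharmonic function $v<0$ on $U$, not identically $-\infty$, such that
$$dd^cv\ge\lambda|v|\,\theta .$$
\end{theorem}

We first derive the consequence that will be used later.

\begin{corollary}\label{smooth}
Under the same assumption, let $L\subset U$ be compact and let $\omega'$ be any Hermitian form on $M$. Then there is a smooth function $u$ near $L$ with $dd^cu\ge\theta-\omega'$.
\end{corollary}
\begin{proof}
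The function $u_0=-\log(-v)$ is plurisubharmonic, and we claim that $dd^cu_0\ge\lambda\theta$. In a coordinate ball, let $\theta_0\le\theta$ be a form with constant coefficients. The convolutions $v_\delta$ of $v$ satisfy $dd^cv_\delta\ge\lambda|v_\delta|\theta_0$, whence
$$dd^c\big(-\log(-v_\delta)\big)\ge\frac{dd^cv_\delta}{|v_\delta|}\ge\lambda\theta_0 .$$
Letting $\delta\to0$ and using the continuity of $\theta$, we get the claim.

The supremum of $v$ on a small ball of radius $r$ about a given point is at least $C\log r$. That of $u_0$ is then at least $-\log(C|\log r|)$, so all Lelong numbers of $u_0$ vanish.

We now use Demailly's regularization theorem \cite{D92}, in the form of \cite[Theorem 2]{BK}: if a quasi-plurisubharmonic function with zero Lelong numbers satisfies $dd^cu_0\ge\gamma$ for a continuous form $\gamma$, then on each relatively compact open set it is the decreasing limit of smooth functions $u_j$ with $dd^cu_j\ge\gamma-\varepsilon_j\omega'$, where $\varepsilon_j\to0$. Take $\gamma=\lambda\theta$ and $u=u_j/\lambda$ with $j$ large.
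\end{proof}

\subsection{A Poincar\'e inequality}
Let $\mathcal E$ be the set of bounded plurisubharmonic functions $v\le0$ on $U$ such that $\{v\le-t\}\Subset U$ for every $t>0$. We use the theory of Bedford and Taylor \cite{BT}. By Lemma \ref{linear}, the measures $\Omega^k\wedge(dd^cv)^{n-k}$ are positive. We denote by $C_1$ the constant of that lemma.

\begin{lemma}\label{poin}
For $v\in\mathcal E$, $1\le k\le n$ and $p\ge2$,
$$\int_U|v|^p\,\Omega^k\wedge(dd^cv)^{n-k}\le pC_1\int_U|v|^{p-1}\,\Omega^{k-1}\wedge(dd^cv)^{n-k+1}.$$
In particular, with $C_2=(n+1)!\,C_1^n$,
\begin{align}
\int_Uv^2\,\theta\wedge(dd^cv)^{n-1}&\le2C_1\int_U|v|\,(dd^cv)^n,\label{P1}\\
\int_U|v|^{n+1}\theta^n&\le C_2\int_U|v|\,(dd^cv)^n.\label{P2}
\end{align}
\end{lemma}
\begin{proof}
Let $f$ be a smooth function on $\R$ which vanishes on $(-\infty,t]$ for some $t>0$. Put $h(s)=\int_0^sf'^2$ and $H(s)=\int_0^sh$. Below, $f,h,H$ stand for their compositions with $-v$, and $S=(dd^cv)^{n-k}$.

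Suppose for a moment that $v$ is smooth. We have
\begin{gather*}
f^2\,\Omega^k\wedge S=d(f^2\alpha\wedge\Omega^{k-1}\wedge S)-2f\,df\wedge\alpha\wedge\Omega^{k-1}\wedge S,\\
df\wedge d^cf=dd^cH+h\,dd^cv .
\end{gather*}
The form $S$ is strongly positive, so Lemma \ref{linear}, with $a=f$ and $\gamma=df$, gives
\begin{equation}\label{local}
\tfrac12f^2\,\Omega^k\wedge S\le C_1h\,\Omega^{k-1}\wedge dd^cv\wedge S+d\Psi,
\end{equation}
where
$$\Psi=f^2\alpha\wedge\Omega^{k-1}\wedge S+C_1\,\Omega^{k-1}\wedge d^c(HS).$$

Inequality \eqref{local} is local, and involves $v$ only through currents $b(v)(dd^cv)^l$ with $b$ smooth. On a bounded interval, $b$ is a difference of convex increasing functions, so these currents converge when $v$ is approximated by its decreasing convolutions. Hence \eqref{local} holds for every $v\in\mathcal E$. All its terms have compact support in $U$, and we obtain
$$\int_Uf^2\,\Omega^k\wedge S\le2C_1\int_Uh\,\Omega^{k-1}\wedge dd^cv\wedge S.$$

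Now let $f(s)$ increase to $s^{p/2}$ on $[0,\infty)$, keeping $0\le f'(s)\le\frac p2s^{p/2-1}$. Then
$$h(s)\le\frac{p^2}{4(p-1)}\,s^{p-1}\le\frac p2\,s^{p-1},$$
and the first assertion follows by monotone convergence. The case $k=1$, $p=2$ is \eqref{P1}. For \eqref{P2}, use $\theta^n\le\Omega^n$ and apply the inequality with $p=k+1$, for $k=n,\dots,1$.
\end{proof}

\subsection{One test form at a time}
Fix a ball $B\Subset U$ on which $\theta>0$, and let $\mathcal K$ be the set of plurisubharmonic functions $v\le0$ on $U$ with $\int_B|v|\,\theta^n=1$. Since $U$ is connected, $\mathcal K$ is a compact convex subset of $L^q_{\rm loc}(U)$ for every finite $q\ge1$ (see \cite[Theorems 3.2.12 and 4.1.8]{Ho}). Let $\mathcal G$ be the cone of smooth positive $(n-1,n-1)$-forms with compact support in $U$, and set
$$\lambda=(2^{n+3}nC_1)^{-1}.$$

\begin{lemma}\label{test}
For every $G\in\mathcal G$ there is $v\in\mathcal K$ such that
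\begin{equation}\label{goal}
\int_Udd^cv\wedge G\ge\lambda\int_U|v|\,\theta\wedge G .
\end{equation}
\end{lemma}
\begin{proof}
Both sides are homogeneous in $v$, so it is enough to find a bounded plurisubharmonic $v\le0$, not identically zero, satisfying \eqref{goal}. Put $\sigma=\theta\wedge G$. If $\sigma=0$, a constant will do. Otherwise, for $N>0$, Lemma \ref{perron} gives $v\in\mathcal E$ with $v\ge-N$ and
$$(dd^cv)^n=g\,\sigma,\qquad g=(1+v/N)^n\le1 .$$
The equation shows that $v\not\equiv0$. Setting $I=\int|v|\,\sigma$, we have
\begin{equation}\label{energy}
\int_U|v|\,(dd^cv)^n\le I .
\end{equation}

We first choose $N$. Since $\mathcal K$ is bounded in $L^{n+1}_{\rm loc}$, H\"older's inequality gives a constant $C_G$, independent of $N$, such that
$$\int|v|^{n+1}\sigma\le C_G\int_B|v|^{n+1}\theta^n .$$
By \eqref{P2} and \eqref{energy}, it follows that
$$\int_{\{v\le-N/2\}}|v|\,\sigma\le\Big(\frac2N\Big)^n\int|v|^{n+1}\sigma\le\Big(\frac2N\Big)^nC_GC_2\,I .$$
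We take $N$ so large that this is at most $I/2$. As $g\ge2^{-n}$ on $\{v>-N/2\}$, we get
\begin{equation}\label{half}
\int|v|\sqrt g\,\sigma\ge2^{-n/2}\,\frac I2 .
\end{equation}

Now apply Lemma \ref{mixed} with $t=\tau|v|$, where $\tau>0$ is a constant, and integrate:
$$\int dd^cv\wedge G+\tau^2\int v^2\,\theta\wedge(dd^cv)^{n-1}\ge\frac{2\tau}{\sqrt n}\int|v|\sqrt g\,\sigma .$$
By \eqref{P1}, \eqref{energy} and \eqref{half},
$$\int dd^cv\wedge G\ge\big(\tau\,(2^nn)^{-1/2}-2C_1\tau^2\big)I .$$
For $\tau=(2^nn)^{-1/2}/(4C_1)$ the right hand side equals $\lambda I$.
\end{proof}

Note that $N$ depends on $G$, whereas $\lambda$ does not.

\begin{proof}[Proof of Theorem \ref{key}]
For $v\in\mathcal K$ and $G\in\mathcal G$, put
$$\Phi(v,G)=\int_Uv\,(dd^cG+\lambda\,\theta\wedge G).$$
This is affine and continuous in $v$, and linear in $G$. Inequality \eqref{goal} reads $\Phi(v,G)\ge0$.

Given $G_1,\dots,G_l\in\mathcal G$, the image of $\mathcal K$ under $v\mapsto(\Phi(v,G_j))_j$ is a compact convex subset of $\R^l$. If it missed $[0,\infty)^l$, there would be numbers $a_j\ge0$ such that $\Phi(v,\sum a_jG_j)<0$ for all $v\in\mathcal K$, contrary to Lemma \ref{test}. So the closed sets $\{v\in\mathcal K:\Phi(v,G)\ge0\}$ have the finite intersection property.

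By compactness, some $v\in\mathcal K$ satisfies \eqref{goal} for all $G\in\mathcal G$. This means that $dd^cv\ge\lambda|v|\theta$. Finally, $v<0$ by the maximum principle.
\end{proof}

\section{Existence of strictly plurisubharmonic functions - II}\label{two}

We return to complex spaces, and prove a local statement from which the Main Theorem will follow.

\begin{theorem}\label{germ}
In the situation $(*)$, if $F$ supports no positive cycle, then there is a smooth strictly plurisubharmonic function on a neighbourhood of $F$.
\end{theorem}

\subsection{Passing through the singular locus}
We need two known results.
\begin{itemize}
\item[(E)] If $Y$ is a closed subspace of $X$ and has a smooth strictly plurisubharmonic function, then so does some neighbourhood of $Y$ in $X$ (Richberg \cite{Ri}; see also \cite[Theorem 4]{D90}).
\item[(R)] Let $Y$ be the singular locus of $X$. After replacing $X$ with a relatively compact open subset, there is a resolution $\pi:\widetilde X\to X$ which is a finite composition of blow-ups with centres over $Y$ (Hironaka; see \cite{BiM}). An effective divisor with support $E=\pi^{-1}(Y)$ then has a relatively ample opposite. A small multiple of the logarithm of the norm of its canonical section, for a suitable metric, is a smooth function $\rho$ on $\widetilde X\setminus E$ which tends to $-\infty$ along $E$ and satisfies
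$$\pi^*\omega+dd^c\rho\ge2\omega'$$
for some Hermitian form $\omega'$ on $\widetilde X$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{germ}]
Replace $X$ with a relatively compact neighbourhood of $\{\varphi\le c_0\}$ on which (R) holds. We argue by induction on $\dim X$, the case of dimension $0$ being trivial. Isolated points of $X$ may be ignored.

The data $(*)$ restrict to the singular locus $Y$, and $F\cap Y$ supports no positive cycle. By induction and (E), there is a smooth strictly plurisubharmonic function $u_1$ on a neighbourhood $W_1$ of $F\cap Y$ in $X$.

Next take $c$ and $\alpha$ from Proposition \ref{cut}. Choose an open set $W_2$ with $F\subset W_2\Subset\{\varphi<c\}$ such that $(d\alpha)^{1,1}\ge\omega$ near $\overline W_2$. By continuity, $\pi^*\alpha$ is admissible on $\{\varphi\circ\pi<c\}$, a relatively compact open subset of $\widetilde X$. Finitely many connected components of this set meet the compact set $L=\pi^{-1}(\overline W_2)$. On each of them, $(d\pi^*\alpha)^{1,1}$ is positive definite at some point. Corollary \ref{smooth}, applied on each of these components with the function $\varphi\circ\pi-c$, gives a smooth function $u$ near $L$ with
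$$dd^cu\ge\pi^*\omega-\omega'.$$
Thus $u_2=u+\rho$ may be regarded as a smooth strictly plurisubharmonic function on $W_2\setminus Y$ which tends to $-\infty$ along $Y$.

It remains to glue $u_1$ and $u_2$. Choose an open set $W$ with $F\cap Y\subset W\Subset W_1\cap W_2$. The compact set $F\cap\partial W$ does not meet $Y$. After subtracting a constant from $u_1$, we have $u_1<u_2-1$ on an open neighbourhood $P\subset(W_1\cap W_2)\setminus Y$ of this compact set. Let $\widetilde{\max}$ be a regularized maximum which equals the maximum when its two arguments differ by at least $1$ (see \cite[I.5.18]{Db}). On $W$ take the function $\widetilde{\max}(u_1,u_2)$, which equals $u_1$ near $Y$. On $P$ and on $W_2\setminus(Y\cup\overline W)$ take $u_2$. These definitions agree on overlaps, and the three open sets cover $F$.
\end{proof}

\subsection{From one class to the whole space}

\begin{lemma}\label{glob}
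Let $w=(w_1,\dots,w_m)$ have smooth plurisubharmonic components on $X$, with $w_1$ an exhaustion function. If there is a smooth strictly plurisubharmonic function $u$ near $\{w=0\}$, then $\{w=0\}\cap\Sigma=\varnothing$.
\end{lemma}
\begin{proof}
For small $c>0$ the compact set $\{|w|\le c\}$ lies in the domain of $u$. With $\chi$ as in the proof of Proposition \ref{cut}, consider the exhaustion function
$$\psi=\chi^2u+A\sum_je^{w_j}.$$
Cover $\{|w|\le c\}$ by finitely many local embeddings, and compute with local extensions of $u$ and $w$. We have
$$dd^c(\chi^2u)=\chi^2dd^cu+2\chi(d\chi\wedge d^cu+du\wedge d^c\chi)+u\,dd^c(\chi^2),$$
and by the Cauchy--Schwarz inequality this is at least
$$\tfrac12\chi^2dd^cu-C\sum_j(dd^cw_j+dw_j\wedge d^cw_j).$$
For large $A$, therefore, $\psi$ is plurisubharmonic on $X$, and strictly so where $\chi\neq0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
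Let $\varphi$ be a smooth plurisubharmonic exhaustion function and $F$ a class.

Suppose that $F$ contains a point $x\notin\Sigma$, and let $\psi$ be a smooth plurisubharmonic function on $X$ which is strictly plurisubharmonic near $x$. Small perturbations of $\psi$ supported near $x$ remain plurisubharmonic, so $x$ is distinguishable from every other point. Thus $F=\{x\}$, and i) holds.

To prove the dichotomy, it remains to show that a class $F$ which supports no positive cycle is disjoint from $\Sigma$. By Lemma \ref{HB}, some open neighbourhood $W$ of $F$ contains the support of no positive cycle. Now $F$ is an intersection of level sets of smooth plurisubharmonic functions, and the level sets of $\varphi$ are compact. Hence there are finitely many such functions $w_1,\dots,w_m$, with $w_1-\varphi$ constant, such that
$$F\subset\{w=0\}\subset W .$$
Theorem \ref{germ}, applied with $w_1$ in place of $\varphi$, gives a smooth strictly plurisubharmonic function near $\{w=0\}$. Lemma \ref{glob} then gives $F\cap\Sigma=\varnothing$.

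a) A Stein space has a smooth strictly plurisubharmonic function, so it carries no positive cycle. Conversely, assume that $X$ carries none, and let $\varphi$ be a plurisubharmonic exhaustion function which is merely continuous. By Theorem \ref{germ} with $m=0$, for each $j\ge1$ there is a smooth strictly plurisubharmonic function $u_j>0$ near $\{\varphi\le j+1\}$. Choose $A_j>0$ with $u_j<A_j$ on this set, and define
$$\psi_j=\begin{cases}\max\big(u_j,\,A_j(\varphi-j)\big)&\text{on }\{\varphi\le j+1\},\\ A_j(\varphi-j)&\text{elsewhere.}\end{cases}$$
Then $\psi_j$ is positive, continuous and plurisubharmonic on $X$, and strictly plurisubharmonic on $\{\varphi<j\}$.

Pick $\varepsilon_j>0$ with $\varepsilon_j\psi_j\le2^{-j}$ on $\{\varphi\le j\}$. Locally uniform limits of continuous plurisubharmonic functions on a complex space are plurisubharmonic, by \cite[Theorem 5.3.1]{FN}. So
\begin{equation}\label{sum}
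\varphi+\sum_j\varepsilon_j\psi_j
\end{equation}
is a continuous strictly plurisubharmonic exhaustion function, and $X$ is Stein by Narasimhan's theorem \cite{Na}.

b) If all positive cycles are supported in $\{\varphi\le c\}$, the dichotomy shows that $\Sigma\subset\{\varphi\le c\}$, because $\varphi$ is constant on classes. Choose smooth plurisubharmonic exhaustion functions $\psi_j\ge0$ such that each point of $X\setminus\Sigma$ has a neighbourhood on which one of them is strictly plurisubharmonic. With suitable $\varepsilon_j>0$, the sum \eqref{sum} is a continuous exhaustion function which is strictly plurisubharmonic outside a compact set. By \cite{Na}, $X$ is a modification of a Stein space at finitely many points.

Conversely, on such a modification the pull-back $\psi$ of a smooth strictly plurisubharmonic function is plurisubharmonic, and strictly so outside the compact exceptional set. Every positive cycle $T$ satisfies $\la T,dd^c\psi\ra=0$, so it is supported in that set.
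\end{proof}

\begin{remark}
In case ii) we do not claim that the support of the cycle is the whole class. Nor does the Main Theorem decide whether $X$ is holomorphically convex when its minimal kernel is not compact.
\end{remark}

\section{Appendix}\label{app}

We keep the notation of Section \ref{one}.

\subsection{Linear algebra}
For a real covector $\gamma$, put $\gamma^c=-\gamma\circ J$, so that $(du)^c=d^cu$.

\begin{lemma}\label{linear}
There is $C_1>0$, depending only on $n$ and on the constant in \eqref{adm}, with the following property. For $1\le k\le n$, $a\in\R$ and any real covector $\gamma$ at a point of $U$, the inequalities $\Omega^k\ge\theta^k\ge0$ and
$$-2a\,\gamma\wedge\alpha\wedge\Omega^{k-1}\le\tfrac12a^2\,\Omega^k+C_1\,\gamma\wedge\gamma^c\wedge\Omega^{k-1}$$
hold on every complex $k$-plane $\Pi$ tangent at that point.
\end{lemma}
\begin{proof}
Write $\Omega=\theta+\kappa+\bar\kappa$, with $\kappa$ of type $(2,0)$. On $\Pi$, the form $\Omega^k$ is the sum of $\theta^k$ and of positive multiples of the forms $\theta^{k-2j}\wedge\kappa^j\wedge\bar\kappa^j$, $j\ge1$, which are nonnegative. This proves the first inequality. Applying it to the complex hyperplane $\Pi\cap\ker\gamma\cap\ker\gamma^c$ (when $\gamma|_\Pi\ne0$), we get
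$$\gamma\wedge\gamma^c\wedge\Omega^{k-1}\ge\gamma\wedge\gamma^c\wedge\theta^{k-1}\ge0\quad\text{on }\Pi .$$

If $\theta|_\Pi$ has a null vector $\xi\ne0$, then by \eqref{adm} the contractions of $\alpha$ and $\Omega$ with $\xi$ and with $J\xi$ vanish. In this case $\gamma\wedge\alpha\wedge\Omega^{k-1}=0$ on $\Pi$, and there is nothing more to prove. Otherwise $\theta$ is a Hermitian metric on $\Pi$, for which $\alpha$ and $\Omega$ have bounded norms. Then, on $\Pi$,
$$|\gamma\wedge\alpha\wedge\Omega^{k-1}|\le C'|\gamma|\,\theta^k,\qquad\gamma\wedge\gamma^c\wedge\theta^{k-1}=\tfrac1k|\gamma|^2\theta^k,$$
and we conclude by $2C'|a||\gamma|\le\frac12a^2+2C'^2|\gamma|^2$.
\end{proof}

\subsection{The Monge--Amp\`ere equation}
In the next lemma the right hand side vanishes at the value $-N$. This is what makes Perron's method work without any strictly plurisubharmonic function.

\begin{lemma}\label{perron}
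Let $\sigma\ge0$ be a continuous form of top degree with compact support in $U$, and let $N>0$. Then there is $v\in\mathcal E$ with $v\ge-N$ and
$$(dd^cv)^n=(1+v/N)^n\sigma .$$
\end{lemma}
\begin{proof}
Let $g(s)=(1+s/N)^n$ on $[-N,0]$, extended by $0$ on the left and by $1$ on the right. Let $\mathcal S$ be the family of plurisubharmonic functions $u$ on $U$ with $-N\le u\le0$ and $(dd^cu)^n\ge g(u)\sigma$. It contains $\max(A\varphi,-N)$ as soon as $A\varphi\le-N$ on the support of $\sigma$.

The family $\mathcal S$ is stable under finite maxima. By Choquet's lemma and the continuity of the Monge--Amp\`ere operator along increasing sequences \cite{BT}, its regularized upper envelope $v$ belongs to $\mathcal S$. Since $A\varphi\le v\le0$ and $\varphi=0$ on $\partial U$, we have $v\in\mathcal E$.

Let $D\Subset U$ be a coordinate ball, and let $h_j\le0$ be continuous functions on $\partial D$ decreasing to $v$. As $g$ is bounded and continuous, Cegrell's theorem \cite{Ce} gives bounded plurisubharmonic functions $u_j$ on $D$, with boundary values $h_j$, such that $(dd^cu_j)^n=g(u_j)\sigma$. Since $g$ is nondecreasing, the comparison principle gives $v\le u_{j+1}\le u_j\le0$. The limit $u_\infty$ solves the same equation.

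The function equal to $u_\infty$ on $D$ and to $v$ elsewhere is plurisubharmonic. It belongs to $\mathcal S$, because $\sigma$ does not charge $\partial D$. Hence $v=u_\infty$ on $D$, and $v$ solves the equation.
\end{proof}

\subsection{A mixed inequality}
For smooth functions, the next lemma is the pointwise inequality used in \cite{Po}.

\begin{lemma}\label{mixed}
Let $G\in\mathcal G$, and let $v$ be a bounded plurisubharmonic function on $U$ with $(dd^cv)^n=g\,\theta\wedge G$, where $g\ge0$ is a bounded Borel function. Then, for every bounded Borel function $t\ge0$,
$$dd^cv\wedge G+t^2\,\theta\wedge(dd^cv)^{n-1}\ge2t\sqrt{g/n}\;\theta\wedge G .$$
\end{lemma}
\begin{proof}
If the inequality holds for all rational constants $t\ge0$, it holds in general, as one sees by taking densities with respect to a common measure. So we assume that $t$ is constant, and work in a chart with Euclidean volume form $dV$. Write $\theta\wedge G=s\,dV$ and $f=gs$.

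For every semipositive $(1,1)$-form $\eta$, the densities with respect to $dV$ satisfy
\begin{equation}\label{trace}
(\eta\wedge G)\,(\theta\wedge\eta^{n-1})\ge\tfrac1n\,\eta^n\,(\theta\wedge G).
\end{equation}
Indeed, by continuity we may assume $\eta>0$. In an $\eta$-orthonormal basis, \eqref{trace} is the inequality $\operatorname{tr}X\operatorname{tr}Y\ge\operatorname{tr}(XY)$ for semipositive Hermitian matrices.

We use the inequality for mixed Monge--Amp\`ere measures \cite{Di}: if $v_1,\dots,v_n$ are bounded and plurisubharmonic and $(dd^cv_j)^n\ge f_j\,dV$, then
$$dd^cv_1\wedge\dots\wedge dd^cv_n\ge(f_1\cdots f_n)^{1/n}dV.$$
It gives $dd^cv\wedge Q^{n-1}\ge f^{1/n}dV$ for every constant positive $(1,1)$-form $Q$ with $Q^n=dV$. Convolving, and taking the infimum over $Q$, we find that the convolutions $v_\delta$ satisfy
$$(dd^cv_\delta)^n\ge f_\delta\,dV,\qquad f_\delta:=\big((f^{1/n})_\delta\big)^n .$$
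By \eqref{trace} and the inequality of arithmetic and geometric means,
$$dd^cv_\delta\wedge G+t^2\,\theta\wedge(dd^cv_\delta)^{n-1}\ge2t\sqrt{f_\delta s/n}\;dV .$$
As $\delta\to0$, the left hand side converges weakly by \cite{BT}, and $f_\delta\to f$ boundedly and almost everywhere. Since $\sqrt{fs}=\sqrt g\,s$, the lemma follows.
\end{proof}

\end{document}
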